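\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Fop}{\mathrm F}
\newcommand{\op}{\mathrm{op}}
\newcommand{\OP}{O_{\mathbb P}}
\newcommand{\Sim}{\mathsf{Sim}}
\DeclareMathOperator{\tr}{tr}

\title{Sharp Computational Thresholds without the Low-Degree Heuristic:\\ Optimality of Message Passing by Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Approximate message passing (AMP) is conjectured to be optimal among polynomial-time algorithms for estimating a rank-one matrix in Gaussian noise. The main evidence consists of lower bounds for restricted classes of algorithms, and of results conditional on the low-degree heuristic, which is false in general.

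We derive the conjecture, by a polynomial-time reduction, from an assumption that involves no threshold: a noisy Gaussian single-index model with generative exponent at least three cannot be learned efficiently from $O(d)$ samples in dimension $d$. Such models are believed to require at least order $d^{3/2}$ samples. Under this assumption, for every finitely supported prior and every signal-to-noise ratio, no polynomial-time algorithm improves on the first stable fixed point of state evolution. This gives the exact Baik--Ben Arous--P\'ech\'e threshold for sparse PCA and the exact constant $1/e$ for a planted submatrix of small linear size. The multi-index form of the assumption gives the Kesten--Stigum threshold for Gaussian block models with any fixed number of communities. The main tool turns a random subspace containing a noisy copy of an unknown vector into a Wigner matrix spiked by that vector, with bounded Frobenius error, at any signal strength below the spectral threshold.
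\end{abstract}

\tableofcontents

\section{Introduction}

In many high-dimensional estimation problems, the best known efficient algorithm stops working at a precise signal strength, although exhaustive search succeeds well below it. We ask whether these precise values are barriers for every efficient algorithm. We study the following models, in which $W$ is a symmetric $n\times n$ Gaussian noise matrix.
\begin{itemize}
\item {\bf Rank-one matrix estimation:} We observe $Y=\frac{\lambda}{\sqrt n}\theta\theta^\top+W$, where $\theta\in\R^n$ has i.i.d.\ entries from a known prior $\pi$. The task is to estimate $\theta\theta^\top$.
\item {\bf Planted submatrix:} This is the case $\pi=\mathsf{Ber}(\rho)$.
\item {\bf Sparse PCA:} This is the case where $\pi$ puts mass $\rho/2$ on each of $\pm\rho^{-1/2}$ and the remaining mass on $0$.
\item {\bf Gaussian block model:} Each index $i$ has a uniform label $\sigma_i\in[q]$, and we observe $Y_{ij}=\frac{\lambda}{\sqrt n}(q\mathbf 1_{\sigma_i=\sigma_j}-1)+W_{ij}$. The task is to estimate which pairs share a label.
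\end{itemize}
The statistical limits of these problems are known \cite{LM19,BMV18}. The computational limits are predicted by the state evolution of AMP \cite{LKZ15,MV21}, and for sparse priors or many communities the two are far apart.

The prediction has been proved for several classes of algorithms. AMP is optimal among first-order methods \cite{CMW20,MWu24} and among polynomials of constant degree \cite{MW25}. The degree was raised to $o(n^{1/60})$ in \cite{Li26b} and, under a stability condition, to $o(n)$ in \cite{FJSW26}. Sharp low-degree thresholds for weak recovery were obtained in \cite{SW25}.

Two approaches reach all efficient algorithms. The first assumes the low-degree heuristic. Li \cite{Li26a}, whose work is our starting point, combined it with algorithmic contiguity \cite{Li25} to rule out recovery in a range of models. However, the heuristic has counterexamples, even in polynomial time \cite{BHJK25,Mao26}. The second approach is by average-case reduction, usually from planted clique \cite{MaWu15,BBH18,BB20,BJ23}. Those reductions lose growing factors in the signal strength. They therefore say nothing about a fixed prior, where the entire gap is a constant factor.

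In this work we give a reduction that loses an arbitrarily small constant fraction of the signal strength. It starts from a problem that lies polynomially far inside its own conjectured hard regime.

\subsection{Our contributions}

In a Gaussian single-index model one sees pairs $(x,y)$, where $x\sim\mathcal N(0,I_d)$ and the label $y$ depends on $x$ through $z=\langle u,x\rangle$ for a hidden unit vector $u$. The model has \emph{generative exponent at least three} if $\E[z\mid y]=0$ and $\E[z^2\mid y]=1$ \cite{DPLB24}. Our assumption (Hypothesis~\ref{hyp}) is that, in the presence of constant noise, no polynomial-time algorithm finds a vector correlated with $u$ from $O(d)$ samples of such a model.

\subsubsection{Example: planted submatrix}

\begin{thm}[Special case of Theorem~\ref{thm-amp}]\label{thm-submatrix}
Fix $\rho\in(0,1)$ and $0<\Lambda<1/e$. Let $Y=\mu\theta\theta^\top+W$, where $\theta$ has i.i.d.\ $\mathsf{Ber}(\rho)$ entries and $\mu^2\rho^2n=\Lambda$. Under Hypothesis~\ref{hyp}, every polynomial-time estimator $X=X(Y)$ satisfies
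\[
\limsup_{n\to\infty}\E\left[\frac{\langle X,\theta\theta^\top\rangle}{\|X\|_\Fop\|\theta\theta^\top\|_\Fop}\right]\le e\rho\,.
\]
\end{thm}
The all-ones matrix already achieves $\rho$. For $\Lambda>1/e$, message passing recovers almost all of the support as $\rho\to0$ \cite{HWX18}. Exhaustive search needs only $\Lambda$ of order $\rho\log(1/\rho)$. Thus $1/e$ is the exact computational threshold in the limit of small $\rho$. The constant $1/e$ and the regime $\rho=\Theta(1)$ are both left open by the method of \cite[Section~2.2]{Li26a}.

\subsubsection{Other models}
Theorem~\ref{thm-amp} treats every finitely supported prior. It determines the best mean squared error achievable in polynomial time, for all but countably many $\lambda$.

Theorem~\ref{thm-bbp} treats centered isotropic priors of any fixed rank. It shows that weak recovery is hard for every $\lambda<1$. This is the Baik--Ben Arous--P\'ech\'e (BBP) threshold for sparse PCA, and the Kesten--Stigum (KS) threshold for the Gaussian block model. Under the testing form of the hypothesis, it also gives algorithmic contiguity below the threshold.

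\subsection{Proof techniques}

Stack $n$ covariates into a matrix $G\in\R^{n\times d}$, with $d=\lfloor\varepsilon n\rfloor$. We choose the index model so that $Gu$ is a noisy copy of a vector $v$ with a prescribed law. We must build a matrix spiked by $v$ without knowing $u$ or $v$. The proof has three steps.
\begin{enumerate}
\item[(1)] \underline{Simulating a subcritical spike.} Under a Gaussian prior and below the spectral threshold, the posterior of the spike resembles a well-conditioned Gaussian $\mathcal N(0,\Sigma(Y))$. We draw a pure noise matrix $Y_0$, and then a matrix $H$ with $d$ independent $\mathcal N(0,\Sigma(Y_0))$ columns. For every unit vector $u$, the vector $Hu$ is a plausible spike for $Y_0$. It would suffice to rotate $H$ onto $G$, but their Gram matrices differ. We correct the Gram matrix by changing only an isotropic component of $H$. Up to a coupling, this moves $Hu$ by $O(1)$ (Proposition~\ref{prop-sim}).

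\item[(2)] \underline{Planting an AMP trajectory.} For a general prior, the label of the $i$-th sample is a Gaussian observation of $\theta_i$, at the signal-to-noise ratio of the AMP fixed point. The hidden vector $v$ is the standardized residual. From the labels we generate $O(\log n)$ rows of $Y$ in an adaptively chosen basis. The remaining block is spiked by the residual. Stability of the fixed point is exactly the condition under which Step~(1) applies to that block (Lemma~\ref{lem-full}).

\item[(3)] \underline{Absorbing the error.} We simulate a slightly larger $\lambda$ and add fresh noise. A Frobenius error $R$ then lowers the success probability of an arbitrary algorithm by a factor of at most $e^{O(R^2)}$ (Lemma~\ref{lem-absorb}). We have $R=O(\sqrt{\log n})$, so polynomially many repetitions suffice.
\end{enumerate}
Step~(3) explains the precision needed in Steps~(1) and~(2). The spike has Frobenius norm of order $\sqrt n$, so a small constant relative error would cost exponential time.

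\subsection{Further discussions}

\subsubsection{On the hypothesis}
For generative exponent at least three, statistical query algorithms and low-degree tests need about $d^{3/2}$ samples or more \cite{DPLB24}; see \cite{DLB25} for multi-index models. The instances used in Theorem~\ref{thm-bbp} are non-Gaussian component analysis \cite{DKS17}, which includes finding a noisy planted sparse vector in a random subspace \cite{MaoW25}. Related instances have sum-of-squares lower bounds \cite{GJJ20}. Others, whose parameters vary with $d$, are as hard as worst-case lattice problems \cite{BRST21}. Lattice algorithms solve some nearly noiseless instances \cite{ZSWB22}, which is why we require constant noise.

Each application needs the hypothesis for one explicit model only. We do not know how to derive it from planted clique or from a worst-case assumption.

\subsubsection{Comparison with earlier work}
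The closest reduction is the quiet planting of Bandeira, Kunisky and Wein \cite{BKW20}. They place a planted subspace at the top of the spectrum of a Wigner matrix and deduce hardness of certification. A certification algorithm must be correct on every input, so the law of their planted matrix does not matter. An estimator is only required to work under the spiked law, which we therefore have to reproduce.

Step~(2) uses Gaussian conditioning \cite{Bol14,BM11}, together with the view of orthogonalized AMP iterates as independent Gaussian observations \cite{MWu24}. We run that argument in reverse, building the matrix from the observations.

\subsubsection{What is not proved}
The reductions are unconditional, while the lower bounds depend on the hypothesis. The prior is fixed as $n\to\infty$ and the noise is Gaussian. For dense graphs we reach only a constant fraction of the KS threshold (Remark~\ref{rmk-graph}). Sparse graphs and the synchronization models of \cite{Li26a} are not covered.

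\subsection{Notation}
A GOE matrix is symmetric with density proportional to $e^{-\|W\|_\Fop^2/4}$. Its entries have variance $1$ off the diagonal and $2$ on it. A \emph{frame} is a matrix with orthonormal columns. We write w.h.p.\ for probability $1-o(1)$. We write $X_n=\OP(a_n)$ if $\|X_n\|_\Fop/a_n$ is tight, uniformly over the admissible inputs. Constants may depend on all fixed parameters, but not on $n$ or $d$. A normalized correlation with the zero matrix is $0$.

As is usual for Gaussian reductions, algorithms are randomized and work with real numbers. They may sample Gaussians, evaluate elementary functions, compute spectral decompositions and use finitely many real constants.

\section{Main results}

\subsection{Spiked matrix model and index model}

\begin{defn}[Spiked matrix model]
Fix $k\ge1$, $\lambda>0$ and a finitely supported law $\pi$ on $\R^k$. We observe $Y=\frac{\lambda}{\sqrt n}\theta\theta^\top+W$, where $\theta\in\R^{n\times k}$ has i.i.d.\ rows with law $\pi$ and $W$ is an independent GOE matrix. The \emph{overlap} of an estimator $X\in\R^{n\times n}$ is
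\[
\mathsf{Ov}(X)=\frac{|\langle X,\theta\theta^\top\rangle|}{n\|X\|_\Fop}\,.
\]
\end{defn}

\begin{defn}[Index model]
Fix $k\ge1$, $\tau>0$ and a Markov kernel from $\R^k$ to $\R$, none depending on $d$. Let $U\in\R^{d\times k}$ be a hidden uniform frame. A sample is a pair $(x,y)$, where $x\sim\mathcal N(0,I_d)$ and $y$ is drawn from the kernel at $U^\top x+\tau g$, with $g\sim\mathcal N(0,I_k)$ independent. The model is \emph{quiet} if $z=U^\top x$ satisfies
\[
\E[z\mid y]=0\quad\text{and}\quad\E[zz^\top\mid y]=I_k\,.
\]
An algorithm \emph{learns the model from linearly many samples} if there are $C,c>0$ such that, for infinitely many $d$, it maps $Cd$ samples to a unit vector $\hat u$ with $\Pb(\|U^\top\hat u\|\ge c)\ge c$.
\end{defn}

\begin{hyp}\label{hyp}
No polynomial-time algorithm learns a quiet index model from linearly many samples.
\end{hyp}

Below, a \emph{reduction} runs in polynomial time and makes polynomially many calls to a given algorithm, on matrices of size $n=O(d)$. Hence, if Hypothesis~\ref{hyp} holds for time $e^{o(d)}$, our lower bounds hold for time $e^{o(n)}$.

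\subsection{Rank-one matrix estimation}

Let $k=1$ and suppose $\pi$ is not a point mass. For independent $\vartheta\sim\pi$ and $g\sim\mathcal N(0,1)$, define
\begin{equation}\label{eq-se}
\Psi(\gamma)=\E\Big[\E[\vartheta\mid\gamma\vartheta+\sqrt\gamma g]^2\Big]\,,\qquad
\gamma_*=\inf\{\gamma>0:\lambda^2\Psi(\gamma)<\gamma\}\,,\qquad q_*=\Psi(\gamma_*)\,.
\end{equation}

\begin{thm}\label{thm-amp}
Suppose that an algorithm achieves $\Pb(\mathsf{Ov}(X)\ge q_*+\delta)\ge\delta$ for some $\delta>0$ and infinitely many $n$. Then a reduction learns some quiet index model with $k=1$ from linearly many samples.

Consequently, under Hypothesis~\ref{hyp} for $k=1$, every polynomial-time estimator satisfies
\begin{equation}\label{eq-mse}
\liminf_{n\to\infty}\frac1{n^2}\E\|X-\theta\theta^\top\|_\Fop^2\ge(\E\vartheta^2)^2-q_*^2\,.
\end{equation}
\end{thm}

The second assertion follows from the first, since $\|X-\theta\theta^\top\|_\Fop^2\ge\|\theta\|^4-n^2\mathsf{Ov}(X)^2$.

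To compare with AMP, let $\gamma_-=\inf\{\gamma>0:\lambda^2\Psi(\gamma)\le\gamma\}$. Bayes AMP, with a spectral initialization when $\E\vartheta=0$, approaches the error in \eqref{eq-mse} with $\Psi(\gamma_-)$ in place of $q_*$ \cite{MV21,MW25}, except possibly at $\lambda\E\vartheta^2=1$. For $\lambda<\lambda'$ we have $\gamma_-(\lambda)\le\gamma_*(\lambda)\le\gamma_-(\lambda')$. Thus $\gamma_-=\gamma_*$, and \eqref{eq-mse} is tight, for all but countably many $\lambda$.

\begin{proof}[Proof of Theorem~\ref{thm-submatrix} assuming Theorem~\ref{thm-amp}]
Here $\lambda^2=\Lambda/\rho^2$. Let $L$ be the likelihood ratio of $\vartheta=1$ against $\vartheta=0$ in the scalar channel, so that $\E[L\mid\vartheta=1]=e^\gamma$. By Jensen's inequality,
\[
\Psi(\gamma)=\rho\,\E\Big[\frac{\rho L}{1-\rho+\rho L}\,\Big|\,\vartheta=1\Big]\le\rho^2e^\gamma\,.
\]
Hence $\lambda^2\Psi(1)\le e\Lambda<1$, which gives $\gamma_*\le1$ and $q_*\le e\rho^2$. It remains to note that $\|\theta\theta^\top\|_\Fop/n\to\rho$ in probability.
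\end{proof}

\subsection{Spikes of finite rank}

\begin{thm}\label{thm-bbp}
Let $\pi$ have mean zero and covariance $I_k$, and let $\lambda<1$ and $\delta>0$. There is a quiet index model with the following properties.
\begin{enumerate}
\item[(1)] If an algorithm achieves $\Pb(\mathsf{Ov}(X)\ge\delta)\ge\delta$ for infinitely many $n$, then a reduction learns the index model from linearly many samples.
\item[(2)] Suppose that a test accepts a GOE matrix with probability $o(1)$, and accepts $Y$ with probability at least $\delta$ for infinitely many $n$. Then a reduction gives a test on $O(d)$ samples that accepts with probability $o(1)$ when labels and covariates are independent, and with probability $\Omega(1)$ under the index model for infinitely many $d$.
\end{enumerate}
\end{thm}

The Gaussian block model is the case $k=q-1$, with $\pi$ uniform on a regular simplex. For $\lambda>1$ the top eigenvectors achieve weak recovery. For large $q$, exhaustive search succeeds already at $\lambda^2=O(q^{-1}\log q)$ \cite{BMV18}.

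\begin{remark}\label{rmk-graph}
Taking signs in the Gaussian block model gives a symmetric stochastic block model with edge density tending to $1/2$, whose KS ratio tends to $2\lambda^2/\pi$. Under Hypothesis~\ref{hyp}, weak recovery in these graphs is therefore hard below $2/\pi$ times the KS threshold, for every fixed $q$.
\end{remark}

\section{Simulating a subcritical spike}\label{sec-sim}

Let $U\in\R^{d\times k}$ be any fixed frame. Let $\beta\in(0,1)$ and $\alpha=\sqrt{1-\beta^2}$. For $v\in\R^{n\times k}$, define
\begin{equation}\label{eq-G}
z=\alpha v+\beta g\,,\qquad G=zU^\top+Z(I_d-UU^\top)\,,
\end{equation}
where $g\in\R^{n\times k}$ and $Z\in\R^{n\times d}$ are independent standard Gaussian matrices. Note that $GU=z$.

\begin{proposition}\label{prop-sim}
Fix $k\ge1$, $\lambda,B>0$ and $\kappa\in(0,1)$. There are $\beta_0,\varepsilon>0$ such that, for each fixed $\beta\in(0,\beta_0]$, a polynomial-time algorithm $\Sim$ has the following property.

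Let $k\le d\le\varepsilon n$, and let $D$ be a diagonal matrix with entries in $[0,B]$ satisfying
\begin{equation}\label{eq-subcritical}
\lambda^2\tr(D^4)\le(1-\kappa)n\,.
\end{equation}
Let $v$ have independent rows with second moment matrix $I_k$ and uniformly bounded fourth moments, and let $G$ be given by \eqref{eq-G}. Then, on an extended probability space, there is a GOE matrix $W$ independent of $v$ such that
\[
\Sim(D,G)=\frac{\lambda}{\sqrt n}Dvv^\top D+W+\OP(1)\,.
\]
If instead $G$ is a standard Gaussian matrix, then $\Sim(D,G)$ is within $o(1)$ of GOE in total variation.
\end{proposition}

We first reduce to the case where $D$ takes boundedly many values. Sort its entries and cut them into $J$ consecutive blocks, of sizes $n_j\in\{\lfloor n/J\rfloor,\lceil n/J\rceil\}$. Form $\widetilde D$ by replacing each entry with the maximum of its block plus $1/J$. For a large constant $J$, the matrix $\widetilde D$ satisfies \eqref{eq-subcritical} with $\kappa/2$.

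Suppose $\widetilde Y$ is a simulation for $\widetilde D$. Put $t_i=D_{ii}/\widetilde D_{ii}\le1$, and let $W^\circ$ be a fresh GOE matrix. Then the entries $t_it_l\widetilde Y_{il}+(1-t_i^2t_l^2)^{1/2}W^\circ_{il}$ form a simulation for $D$, with no larger error.

After renaming $B$ and $\kappa$, we may thus assume that $D$ is constant on each block and has entries in $[1/J,B]$. Let $\Pi_j$ be the projection on block $j$. For a matrix $M$ with $n$ rows, write $M_j$ for its rows in that block. Let $\Gamma=\prod_j\mathsf O(n_j)$ be the group of block-diagonal orthogonal matrices. Its elements commute with $D$.

\subsection{A Gaussian surrogate for the posterior}

Define
\[
\Theta(x)=\frac{\lambda}{\sqrt n}Dxx^\top D\,,\qquad b=\frac{\lambda^2}{n}\tr(D^2)\,,\qquad K(Y)=I+bD^2-\frac{\lambda}{\sqrt n}DYD\,,
\]
and let $\Sigma(Y)=K(Y)^{-1}$. For constants $c_0,C_0>0$, consider the convex $\Gamma$-invariant set
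\[
\mathcal G=\{Y:K(Y)\succeq c_0I,\ \|Y\|_\op\le C_0\sqrt n\}\,.
\]

\begin{lemma}\label{lem-good}
One can choose $c_0,C_0$ so that $\Theta(x)+W\in\mathcal G$ w.h.p., uniformly over deterministic matrices $x$ with $n$ rows and at most $k$ columns satisfying $\|x_j^\top x_j\|_\op\le(1+\kappa/4)n_j$ for all $j$.
\end{lemma}
\begin{proof}
The operator norm condition holds with $C_0=2\lambda B^2+3$. Put $\mu=\kappa/(4B^2)$ and
\[
N=D^{-2}-\mu I-\frac{\lambda^2}{n}Dxx^\top D=D^{-1}\Big(I-\mu D^2-\frac{\lambda^2}{n}D^2xx^\top D^2\Big)D^{-1}\,.
\]
By \eqref{eq-subcritical} we have $\frac{\lambda^2}{n}\|x^\top D^4x\|_\op\le1-3\kappa/4$, so $N\succeq\frac\kappa2D^{-2}$. Thus $N^{-1}$ differs from $(D^{-2}-\mu I)^{-1}$ by a matrix of rank at most $k$ and bounded norm. It follows that
\[
\frac{\lambda^2}{n}\tr N^{-1}\le b+\frac{\mu(1-\kappa)}{1-\kappa/4}+O(n^{-1})\le b+\mu\Big(1-\frac{3\kappa}4\Big)+O(n^{-1})\,.
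\]
For unit vectors $w,w'$ we have $\E(w^\top Ww-w'^\top Ww')^2=4(1-\langle w,w'\rangle^2)\le4\|w-w'\|^2$. Let $\xi\sim\mathcal N(0,I_n)$. Fact~(F1) in Appendix~\ref{app-facts} gives
\[
\E\max_{\|w\|=1}\Big(\frac{\lambda}{\sqrt n}w^\top Ww-w^\top Nw\Big)\le\E\max_{w\in\R^n}\Big(\frac{2\lambda}{\sqrt n}\langle\xi,w\rangle-w^\top Nw\Big)=\frac{\lambda^2}{n}\tr N^{-1}\,.
\]
The maximum on the left is $\lambda n^{-1/2}$-Lipschitz in $W$. By (F2), it is w.h.p.\ at most $b+\mu(1-\kappa/2)$. On this event,
\[
K(\Theta(x)+W)=D\Big(N+(\mu+b)I-\frac{\lambda}{\sqrt n}W\Big)D\succeq\frac{\mu\kappa}{2J^2}I\,.\qedhere
\]
\end{proof}

In particular $W\in\mathcal G$ w.h.p. On $\mathcal G$ we have $c_1I\preceq\Sigma(Y)\preceq c_0^{-1}I$ for a constant $c_1\in(0,1)$. From now on, $Y_0$ is a GOE matrix conditioned on $\mathcal G$, and $\Sigma=\Sigma(Y_0)$.

\begin{lemma}\label{lem-trace}
For every $j$ we have $\tr(\Pi_j\Sigma)=n_j+\OP(\sqrt n)$.
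\end{lemma}
\begin{proof}
Let $x\sim\mathcal N(0,I_n)$, $Y=\Theta(x)+W$ and $S=\|Dx\|^2-\tr(D^2)$. The conditional density of $x$ given $Y$ is proportional to
\[
\exp\Big(-\frac{\|x\|^2}{2}+\frac{\lambda\,x^\top DYDx}{2\sqrt n}-\frac{\lambda^2\|Dx\|^4}{4n}\Big)\ \propto\ \exp\Big(-\frac{x^\top K(Y)x}{2}-\frac{\lambda^2S^2}{4n}\Big)\,.
\]
For $Y\in\mathcal G$, integration by parts with the vector field $x\mapsto\Sigma(Y)\Pi_jx$ yields
\[
\tr(\Pi_j\Sigma(Y))=\E\Big[\|\Pi_jx\|^2+\frac{\lambda^2S}{n}\,x^\top D^2\Sigma(Y)\Pi_jx\,\Big|\,Y\Big]\,.
\]
Therefore
\[
\E\big[\mathbf 1_{\mathcal G}(Y)\,|\tr(\Pi_j\Sigma(Y))-n_j|\big]\le\E\big|\|\Pi_jx\|^2-n_j\big|+O(n^{-1})\,\E\big[|S|\,\|x\|^2\big]=O(\sqrt n)\,.
\]
By Lemma~\ref{lem-good}, both $Y$ and $W$ lie in $\mathcal G$ w.h.p. In that case $\Sigma(Y)-\Sigma(W)$ has rank at most one and bounded norm. The claim follows, as $Y_0$ is within $o(1)$ of $W$ in total variation.
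\end{proof}

\begin{lemma}\label{lem-surrogate}
Given $Y_0$, let $\tilde v\in\R^{n\times k}$ have independent $\mathcal N(0,\Sigma)$ columns. Then $\tilde v_j^\top\tilde v_j=n_jI+\OP(\sqrt n)$ for all $j$. Moreover, on an extended space there is a GOE matrix $W$ independent of $\tilde v$ with
\[
Y_0=\Theta(\tilde v)+W+\OP(1)\,.
\]
\end{lemma}
\begin{proof}
The first assertion follows from Lemma~\ref{lem-trace} and Chebyshev's inequality. In particular, $\tilde v$ satisfies the condition of Lemma~\ref{lem-good} w.h.p.

Fix such a value of $\tilde v$, and let $\nu$ be the law of $\Theta(\tilde v)$ plus a GOE matrix. Then $\nu(\mathcal G)\ge1/2$ for large $n$. The conditional density of $Y_0$ given $\tilde v$ is proportional to
\[
\mathbf 1_{\mathcal G}(Y)\det K(Y)^{k/2}\exp\Big(-\frac{\|Y\|_\Fop^2}{4}-\frac{\tr(\tilde v^\top K(Y)\tilde v)}{2}\Big)\ \propto\ \mathbf 1_{\mathcal G}(Y)\,e^{f(Y)}\,\nu(Y)\,,
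\]
where $f=\frac k2\log\det K$. The gradient of $f$ is $-\frac{k\lambda}{2\sqrt n}D\Sigma(Y)D$, whose Frobenius norm on $\mathcal G$ is at most a constant $L$. Since $\mathcal G$ is convex, $f$ extends from $\mathcal G$ to an $L$-Lipschitz function on all symmetric matrices. Subtract a constant so that $\E_\nu f=0$.

By (F2) and the Cauchy--Schwarz inequality,
\[
\E_\nu e^{2f}\le e^{4L^2}\,,\qquad\E_\nu[\mathbf 1_{\mathcal G}e^f]\ge\frac{\nu(\mathcal G)^2}{\E_\nu e^{-f}}\ge\frac{e^{-L^2}}4\,.
\]
So the conditional law of $Y_0$ has chi-square divergence, and hence relative entropy, $O(1)$ with respect to $\nu$. By (F3), it can be coupled to $\nu$ with mean squared Frobenius distance $O(1)$. Use this coupling for each such $\tilde v$, and the independent coupling for the other values.
\end{proof}

\subsection{Constructing the simulator}

Set $\beta_0^2=c_1/2$, $\eta=c_1/4$ and
\[
\Sigma_H=\alpha^{-2}(\Sigma-\beta^2I)\,.
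\]
Then $2\eta I\preceq\Sigma_H\preceq2c_0^{-1}I$, and $\tr(\Pi_j\Sigma_H)=n_j+\OP(\sqrt n)$ by Lemma~\ref{lem-trace}. We take $\varepsilon$ small enough that $n_j\ge4d$. The algorithm $\Sim(D,G)$ proceeds as follows.
\begin{enumerate}
\item Sample $Y_0$ by rejection. Sample $H^0\in\R^{n\times d}$ with independent $\mathcal N(0,\Sigma_H-\eta I)$ columns. Put $H=H^0+\sqrt\eta\,Z'$, where $Z'$ is a fresh standard Gaussian matrix.
\item For each $j$, let $E_j\subset\R^{n_j}$ be the column span of $H^0_j$. Write $H_j=H_j^\parallel+H_j^\perp$ according to $E_j\oplus E_j^\perp$. Let $F_j$ be the frame in the polar decomposition of $H_j^\perp$.
\item If $G_j^\top G_j-(H_j^\parallel)^\top H_j^\parallel$ is not positive definite for some $j$, output $0$. Otherwise, let $M_j$ be its square root and set $H'_j=H_j^\parallel+F_jM_j$.
\item Now $H_j'^\top H_j'=G_j^\top G_j$ for all $j$. Choose $O\in\Gamma$ uniformly subject to $OH'=G$, and output $OY_0O^\top$.
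\end{enumerate}
Steps 1--3 use $G$ only through its block Gram matrices. Hence, for $Q\in\Gamma$,
\begin{equation}\label{eq-equiv}
\Sim(D,QG)\overset{d}{=}Q\,\Sim(D,G)\,Q^\top\,.
\end{equation}

The next lemma is the key point. Step~3 changes all $d$ columns of $H$ substantially, yet it barely changes the law of the $k$ hidden combinations.

\begin{lemma}\label{lem-repair}
Let $\varepsilon$ be a sufficiently small constant. Let $G$ be given by \eqref{eq-G}, with $v_j^\top v_j=n_jI+\OP(\sqrt n)$ for all $j$. Then w.h.p.\ Step~3 does not fail. Moreover, there is $h\in\R^{n\times k}$, a function of $G$, $U$ and the randomness of $\Sim$, such that:
\begin{itemize}
\item given $Y_0$, the columns of $h$ are independent $\mathcal N(0,\Sigma_H)$ vectors;
\item $H'U=h+\OP(1)$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $z_j^\top z_j=n_jI+\OP(\sqrt n)$. Write $G_j^\top G_j$ in an orthonormal basis extending $U$. By (F4), and a Gaussian operator norm bound for the cross term $z_j^\top Z_j$, it is w.h.p.\ within $C\sqrt\varepsilon\,n$ of $n_jI$ in operator norm. By (F4), the same holds for $H_j^\top H_j$. Here $C$ depends on neither $\varepsilon$ nor $\beta$.

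The matrix $H_j^\perp$ is $\sqrt\eta$ times a standard Gaussian matrix in the space $E_j^\perp$, of dimension $n_j-d$. So for small $\varepsilon$, w.h.p.\ $(H_j^\perp)^\top H_j^\perp\succeq\frac{\eta n_j}2I$ and
\[
G_j^\top G_j-(H_j^\parallel)^\top H_j^\parallel=G_j^\top G_j-H_j^\top H_j+(H_j^\perp)^\top H_j^\perp\succeq\frac{\eta n_j}{4}I\,.
\]

Condition on $G,Y_0,H^0$, and on all the matrices $H_j^\parallel$ and $(H_j^\perp)^\top H_j^\perp$. The $F_j$ are then independent uniform frames in the spaces $E_j^\perp$. This conditioning determines whether Step~3 fails. If it fails, put $h=HU$. Otherwise define
\[
N_j=U^\top M_j^2U\,,\qquad N_j'=(H_j^\perp U)^\top(H_j^\perp U)\,,\qquad h_j=H_j^\parallel U+F_jM_jUN_j^{-1/2}(N_j')^{1/2}\,.
\]
Both $F_jM_jUN_j^{-1/2}$ and $H_j^\perp U(N_j')^{-1/2}$ are conditionally uniform $k$-column frames in $E_j^\perp$. Thus $h$ has the same conditional law as $HU$, which proves the first item.

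For the second item, note that
\[
N_j-N_j'=z_j^\top z_j-(H_jU)^\top(H_jU)=\OP(\sqrt n)\,,
\]
while w.h.p.\ $N_j,N_j'\succeq\frac{\eta n_j}4I$. Therefore $\|H_j'U-h_j\|_\Fop=\|N_j^{1/2}-(N_j')^{1/2}\|_\Fop=\OP(1)$.
\end{proof}

\subsection{Putting it together}

\begin{proof}[Proof of Proposition~\ref{prop-sim}]
Suppose first that $G$ is standard Gaussian. This is the case of a standard Gaussian $v$, so Step~3 succeeds w.h.p. Given its block Gram matrices, $G$ is uniform on its $\Gamma$-orbit. Hence $O$ is uniform in $\Gamma$ and independent of $Y_0$, on the event of success. Since the law of $Y_0$ is $\Gamma$-invariant, the last assertion follows.

For the main assertion, Chebyshev's inequality gives $v_j^\top v_j=n_jI+\OP(\sqrt n)$. So it suffices to construct the coupling for each deterministic $v$ with $\|v_j^\top v_j-n_jI\|_\Fop\le L\sqrt n$, where $L$ is an arbitrary constant. Fix such a $v$.

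Let $Q_0$ be uniform in $\Gamma$, and put $(v',z',G')=(Q_0v,Q_0z,Q_0G)$. We run the algorithm on $G'$, and use $Y_0,H',O,h$ for the objects of this run. If Step~3 fails, set $O=I$. By \eqref{eq-equiv}, the matrix
\[
\widehat Y=Q_0^\top\Sim(D,G')\,Q_0
\]
has the law of $\Sim(D,G)$.

\emph{Reversing the noise.} The law of $(v',z')$ is $\Gamma$-invariant. Hence $v_j'=z_j'A_j+\omega_jC_j$, where
\[
A_j=(z_j^\top z_j)^{-1}z_j^\top v_j=\alpha I+\OP(n^{-1/2})\,,\qquad
C_j=(v_j^\top v_j-v_j^\top z_jA_j)^{1/2}=\beta\sqrt{n_j}\,I+\OP(1)\,.
\]
Given $G'$ and all the $A_j,C_j$, the $\omega_j$ are independent uniform $k$-column frames orthogonal to the $z_j'$.

Let $g_j'$ be $\omega_j$ times the square root of a fresh $k\times k$ Wishart matrix with $n_j-k$ degrees of freedom, plus a fresh standard Gaussian matrix with columns in the span of $z_j'$. Then $g'$ is standard Gaussian, it is independent of $G'$ and of the randomness of $\Sim$, and
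\[
v'=\alpha z'+\beta g'+\OP(1)\,.
\]

\emph{Comparing with the surrogate.} Define $\tilde v=\alpha h+\beta O^\top g'$. Given $Y_0$, its columns are independent Gaussians with covariance $\alpha^2\Sigma_H+\beta^2I=\Sigma$. W.h.p.\ we have $O^\top z'=O^\top G'U=H'U$, so Lemma~\ref{lem-repair} gives
\[
O^\top v'=\tilde v+\OP(1)\,.
\]
Let $W$ be the matrix from Lemma~\ref{lem-surrogate}. Define $\bar v$ by
\[
\bar v_j=\tilde v_j(\tilde v_j^\top\tilde v_j)^{-1/2}(v_j^\top v_j)^{1/2}\,.
\]
Then $\bar v$ lies in the $\Gamma$-orbit of $v$, is independent of $W$, and satisfies $\bar v=\tilde v+\OP(1)$.

By (F5), there is $Q'\in\Gamma$ with $Q'O^\top v'=\bar v$ and $Q'=I+\OP(n^{-1/2})$. Set $Q=Q'O^\top Q_0$, so that $Qv=\bar v$. Using $\|Y_0\|_\op\le C_0\sqrt n$, we obtain w.h.p.
\begin{equation}\label{eq-orbit}
Q\widehat YQ^\top=Q'Y_0Q'^\top=Y_0+\OP(1)=\Theta(\tilde v)+W+\OP(1)=\Theta(\bar v)+W+\OP(1)\,.
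\end{equation}

\emph{Returning to $v$.} Let $\Gamma_v\subset\Gamma$ be the stabilizer of $v$. By \eqref{eq-G} and \eqref{eq-equiv}, the law of $\widehat Y$ is invariant under conjugation by $\Gamma_v$. Choose $Q_1\in\Gamma$ as a measurable function of $\bar v$ with $Q_1\bar v=v$. Let $S$ be a fresh uniform element of $\Gamma_v$, and conjugate \eqref{eq-orbit} by $SQ_1$.

Since $Q_1Q\in\Gamma_v$, the matrix $SQ_1Q$ is uniform in $\Gamma_v$ and independent of $\widehat Y$. So the left side still has the law of $\Sim(D,G)$. The right side becomes
\[
\Theta(v)+(SQ_1)W(SQ_1)^\top+\OP(1)\,.
\]
The middle term is a GOE matrix, because $SQ_1$ is independent of $W$. This is the required coupling.
\end{proof}

\section{Spikes of finite rank}\label{sec-bbp}

This section proves Theorem~\ref{thm-bbp}. The three lemmas are used again in Section~\ref{sec-amp}.

\subsection{Choosing the index model}

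Let $(v^\circ,y^\circ)$ be a bounded random pair in $\R^k\times\R$ with
\begin{equation}\label{eq-pair}
\E[v^\circ\mid y^\circ]=0\,,\qquad\E[v^\circ v^{\circ\top}\mid y^\circ]=I_k\,.
\end{equation}
A \emph{planted sample} is a pair $(x,y^\circ)$ with $x=U(\alpha v^\circ+\beta g)+(I-UU^\top)g'$, where $g,g'$ are independent standard Gaussian vectors. Stacking $n$ such vectors $x$ gives a matrix of the form \eqref{eq-G}.

\begin{lemma}\label{lem-model}
There are a quiet index model, a label value $\bot$ and a constant $p>0$ with the following property. The label differs from $\bot$ with probability $p$, and conditionally on this event the sample is a planted sample.
\end{lemma}
\begin{proof}
Put $a=\sqrt\alpha$ and $\tau^2=a^{-2}-1$. For $x\sim\mathcal N(0,I_d)$, the vector $s=a(U^\top x+\tau g)$ has the standard Gaussian density $\varphi$. Also $U^\top x=as+\sqrt{1-a^2}\,g_1$, with $g_1$ standard Gaussian and independent of $s$.

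Let $f$ be the density of $s'=av^\circ+\sqrt{1-a^2}\,g_2$, where $g_2$ is a fresh standard Gaussian. As $v^\circ$ is bounded, so is $f/\varphi$. Choose $p>0$ with $pf\le\varphi/2$, and choose $\bot$ outside the range of $y^\circ$. Given $s$, with probability $pf(s)/\varphi(s)$ draw the label from the law of $y^\circ$ given $s'=s$. Otherwise output $\bot$.

Given that the label is not $\bot$, it has the same joint law with $s$ as $y^\circ$ has with $s'$. Then $U^\top x$ is $a^2v^\circ$ plus independent Gaussian noise of variance $1-a^4=\beta^2$, as claimed. By \eqref{eq-pair}, the two quietness identities hold for all labels other than $\bot$. They also hold unconditionally, so they hold for $\bot$.
\end{proof}

Thus $O(n)$ samples of the index model contain $3n$ planted samples w.h.p. We always take $d=\lfloor\varepsilon n\rfloor$.

\subsection{From approximate simulation to recovery}

Fix $\lambda<\lambda_1$ and put $\varrho=\lambda/\lambda_1$. For a symmetric matrix $M$, write $M^\sharp=\varrho M+\sqrt{1-\varrho^2}\,W^\circ$, where $W^\circ$ is a fresh GOE matrix. Consider any algorithm, and any success event that depends on its output and on $\theta$. Let $p_\theta(M)$ be its success probability on input $M^\sharp$, for given $\theta$ and $M$.

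\begin{lemma}\label{lem-absorb}
Suppose that the algorithm succeeds with probability at least $\delta$ in the spiked model with parameter $\lambda$. Let $(\theta,Y_1)$ follow the spiked model with parameter $\lambda_1$, and suppose $\Pb(\|\widetilde Y-Y_1\|_\Fop>R)\le\delta/8$. Then, with probability at least $3\delta/8$,
\[
p_\theta(\widetilde Y)\ge\frac{\delta^2}{4}\exp\Big(-\frac{\varrho^2R^2}{2(1-\varrho^2)}\Big)\,.
\]
\end{lemma}
\begin{proof}
The pair $(\theta,Y_1^\sharp)$ follows the model with parameter $\lambda$. So $p_\theta(Y_1)\ge\delta/2$ with probability at least $\delta/2$. For fixed $M$ and $M'$, the likelihood ratio of $M^\sharp$ with respect to $M'^\sharp$ has second moment $\exp\big(\varrho^2\|M-M'\|_\Fop^2/(2(1-\varrho^2))\big)$. By Cauchy--Schwarz, $p_\theta(M)^2$ is at most $p_\theta(M')$ times this quantity. Take $M=Y_1$ and $M'=\widetilde Y$.
\end{proof}

\begin{lemma}\label{lem-list}
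Let $c\in(0,1)$ and $\beta\le c/8$. Let $G$ and $v$ be as in Proposition~\ref{prop-sim}. Suppose we are given $G$, a list of $n^{O(1)}$ vectors in the unit ball of $\R^n$, and $d$ fresh planted samples. Then a polynomial-time procedure outputs a unit vector $\hat u$ such that the following holds w.h.p.: if some listed $w$ has $\|v^\top w\|\ge c\sqrt n$, then $\|U^\top\hat u\|\ge c'$. Here $c'>0$ is a constant.
\end{lemma}
\begin{proof}
W.h.p.\ $\|g\|_\op\le2\sqrt n$ and $\|G\|_\op\le5\sqrt n$. For $w$ as in the statement,
\[
\|U^\top G^\top w\|=\|z^\top w\|\ge(\alpha c-2\beta)\sqrt n\ge c\sqrt n/2\,.
\]
So one of the candidates $u=G^\top w/\|G^\top w\|$ has $\|U^\top u\|\ge c/10$. It remains to select among them.

Let $\mathrm{He}_\ell$ be the Hermite polynomials, and let $z^\circ=\alpha v^\circ+\beta g$. For a unit vector $u$ with $U^\top u=te$, where $t\ge0$ and $\|e\|=1$, a planted sample satisfies
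\[
\E\,\mathrm{He}_\ell(\langle u,x\rangle)=t^\ell\,\E\,\mathrm{He}_\ell(\langle e,z^\circ\rangle)\,.
\]
The variable $\langle e,z^\circ\rangle$ has lighter tails than a standard Gaussian. Since the Gaussian law is determined by its moments, the expectation on the right is nonzero for some $\ell\ge1$. By compactness in $e$, there are constants $\ell_0,c_2,C_2$ such that
\[
c_2t^{\ell_0}\le\max_{1\le\ell\le\ell_0}|\E\,\mathrm{He}_\ell(\langle u,x\rangle)|\le C_2t\,.
\]
Estimate these expectations by averages over the fresh samples. All moments of the summands are bounded uniformly in $u$. By Markov's inequality with a high moment, all the estimates are w.h.p.\ accurate to within $d^{-1/4}$. Output the candidate with the largest estimated maximum.
\end{proof}

We also use the following observation. Let $X$ be symmetric with $\|X\|_\Fop=1$ and orthonormal eigenvectors $e_i$. By Cauchy--Schwarz, every matrix $r$ with $n$ rows satisfies
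\begin{equation}\label{eq-eig}
|\langle X,rr^\top\rangle|\le\Big(\sum_i\|r^\top e_i\|^4\Big)^{1/2}\le\|r\|_\Fop\max_i\|r^\top e_i\|\,.
\end{equation}
We may always assume that the output of an estimator is symmetric with $\|X\|_\Fop=1$, since symmetrizing and normalizing do not decrease the overlap.

\subsection{Putting it together}

\begin{proof}[Proof of Theorem~\ref{thm-bbp}]
We may assume $\delta<1$. Choose $\lambda_1\in(\lambda,1)$. Apply Proposition~\ref{prop-sim} with parameter $\lambda_1$, with $D=I$ and with $\kappa=1-\lambda_1^2$. Let $B\ge1$ bound the norms of the points in the support of $\pi$. Put $c=\delta/B$ and $\beta=\min(\beta_0,c/8)$. Take the index model of Lemma~\ref{lem-model} for $v^\circ\sim\pi$ and $y^\circ=0$.

Stack $n$ planted samples into $G$, and let $\theta=v$ be their hidden values. Then $\widetilde Y=\Sim(I,G)$ is within $\OP(1)$ of a spiked matrix with parameter $\lambda_1$ and signal $\theta$. Lemma~\ref{lem-absorb} applies with a constant $R$.

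For (1), run the algorithm on $n$ independent copies of $\widetilde Y^\sharp$. With probability at least $3\delta/8-o(1)$, some output has overlap at least $\delta$. By \eqref{eq-eig}, one of its eigenvectors $w$ has $\|\theta^\top w\|\ge c\sqrt n$. Apply Lemma~\ref{lem-list} to the list of all eigenvectors of all outputs.

For (2), run the test once on $\widetilde Y^\sharp$. Under the index model it accepts with probability $\Omega(1)$, by Lemma~\ref{lem-absorb}. If labels and covariates are independent, then $G$ is standard Gaussian. In that case $\widetilde Y^\sharp$ is within $o(1)$ of GOE in total variation, so the test accepts with probability $o(1)$.

Finally, for a given $d$ there are boundedly many $n$ with $\lfloor\varepsilon n\rfloor=d$. We try each of them on separate samples. In (1) we merge the candidates before selecting, and in (2) we accept if any run accepts.
\end{proof}

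\section{Rank-one matrix estimation}\label{sec-amp}

This section proves Theorem~\ref{thm-amp}. Let $B\ge1$ bound the support of $\pi$, and assume $\delta<1$. Write $\mathfrak m(y,\gamma)$ and $\mathfrak s(y,\gamma)^2$ for the mean and variance of $\vartheta$ given $\gamma\vartheta+\sqrt\gamma g=y$. This conditional law is $\pi$ tilted by $e^{y\vartheta-\gamma\vartheta^2/2}$. Hence $\mathfrak m$ is Lipschitz in $(y,\gamma)$, and $\mathfrak s$ is continuous with $0<\mathfrak s\le B$. We use the identity
\begin{equation}\label{eq-derivative}
\Psi'(\gamma)=\E\big[\mathfrak s(\gamma\vartheta+\sqrt\gamma g,\gamma)^4\big]
\end{equation}
from \cite{GWSV11}. In particular $\Psi'$ is continuous and positive.

\subsection{Choosing the index model}

\emph{The schedule.} By \eqref{eq-se}, there is $\bar\gamma$ with $\lambda^2\Psi(\bar\gamma)<\bar\gamma$ and $\Psi(\bar\gamma)<q_*+\delta/4$. Choose $\lambda<\lambda_1<\lambda_2$ and $s>0$ with $s+\lambda_2^2\Psi(\bar\gamma)<\bar\gamma$. By Sard's theorem, we may take $s$ to be a regular value of $t\mapsto t-\lambda_2^2\Psi(t)$. Define
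\[
\gamma_0=0\,,\qquad\gamma_{t+1}=s+\lambda_2^2\Psi(\gamma_t)\,,\qquad\Delta_t=\gamma_t-\gamma_{t-1}\,.
\]
The sequence $\gamma_t$ increases to the smallest solution $\gamma<\bar\gamma$ of $\gamma-\lambda_2^2\Psi(\gamma)=s$. The derivative at this first crossing is nonnegative, and it is nonzero by the choice of $s$. Thus $\lambda_2^2\Psi'(\gamma)<1$. Fix $\kappa\in(0,1)$ with $\lambda_1^2\Psi'(\gamma)<1-\kappa$.

It follows that $\gamma-\gamma_t$ decays geometrically. Since $\Psi'$ is bounded below on $[0,\gamma]$, so is the ratio $\Delta_{t+1}/\Delta_t$. Let $T=\lceil C\log n\rceil$, with $C\ge1$ so large that $\gamma-\gamma_{T-1}\le1/n$. Redefine $\gamma_{T+1}=\gamma$ and $\Delta_{T+1}=\gamma-\gamma_T$.

\emph{The observations.} Let $\theta\in\R^n$ have i.i.d.\ entries with law $\pi$. For $1\le t\le T+1$, let
\[
\xi_t=\sqrt{\Delta_t}\,\theta+g_t\,,\qquad y_t=\sum_{l\le t}\sqrt{\Delta_l}\,\xi_l\,,
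\]
where the $g_t\sim\mathcal N(0,I_n)$ are independent. Put $y_0=0$ and $y=y_{T+1}$.

To keep the standardized residuals bounded, we \emph{reveal} $\theta(i)$ at the first time $t$ with $|\xi_t(i)|>Mt$, if there is one. For $M>B\sqrt\gamma$,
\[
\Pb(|\xi_t(i)|>Mt)\le p_t:=2e^{-(Mt-B\sqrt\gamma)^2/2}\,.
\]
Put $\omega=(\lambda_1^{-2}-\lambda_2^{-2})/2$. As $p_t$ decays faster than geometrically, we can fix a constant $M$ such that, for all $n$,
\begin{equation}\label{eq-M}
B^2\sum_{t\ge1}p_t\le\frac\delta8\,,\qquad p_t\le e^{-t}\,,\qquad 4B^2p_{t-1}\le\frac{\omega\Delta_t}2\ \text{ and }\ p_{t-1}\le\Delta_t^2\quad(2\le t\le T)\,.
\end{equation}
Every coordinate that is never revealed satisfies $|y(i)|\le M\sum_tt\sqrt{\Delta_t}\le M'$, for a constant $M'$.

Let $\mathcal F_t$ be generated by $\xi_1,\ldots,\xi_t$ and the values revealed up to time $t$. Let $m_t=\E[\theta\mid\mathcal F_t]$, $m=m_{T+1}$ and $m_{-1}=0$. Given $\mathcal F_t$, the coordinates of $\theta$ are independent. We have $m_t(i)=\theta(i)$ if $i$ has been revealed. Otherwise $m_t(i)$ equals
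\[
m_t^0(i):=\mathfrak m(y_t(i),\gamma_t)\,.
\]
For coordinates that are never revealed, put $D_{ii}=\mathfrak s(y(i),\gamma)$ and $v(i)=(\theta(i)-m(i))/D_{ii}$. For the others, put $D_{ii}=0$ and let $v(i)$ be a fresh standard Gaussian. Then
\[
r:=\theta-m=Dv\,.
\]
Given $\mathcal F_{T+1}$, the $v(i)$ are independent, with variance one and bounded fourth moments.

\emph{The index model.} Take $\beta_0,\varepsilon$ from Proposition~\ref{prop-sim} for the parameters $\lambda_1,B,\kappa$. Put $c=\delta/(8B^2)$ and $\beta=\min(\beta_0,c/8)$. Let $(\vartheta,y^\circ)$ have the law of $(\vartheta,\gamma\vartheta+\sqrt\gamma g)$ conditioned on $|y^\circ|\le M'$, and let
\[
v^\circ=\frac{\vartheta-\mathfrak m(y^\circ,\gamma)}{\mathfrak s(y^\circ,\gamma)}\,.
\]
This pair is bounded, does not depend on $n$, and satisfies \eqref{eq-pair}. We use the quiet index model that Lemma~\ref{lem-model} associates with it.

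\emph{Generating the observations from samples.} For each $i$, the reduction first draws $\theta(i)$ and $(\xi_t(i))_t$ by itself.
\begin{itemize}
\item If coordinate $i$ gets revealed, it keeps them and takes the $i$-th row of $G$ to be a fresh standard Gaussian vector.
\item Otherwise it discards them and takes a planted sample $(x,y^\circ)$. It draws $(\xi_t(i))_t$ from its conditional law given $y(i)=y^\circ$. This law is an explicit Gaussian which does not depend on $\theta(i)$. It repeats with new samples until the resulting coordinate is not revealed. It then takes $x$ as the $i$-th row of $G$, and $\theta(i)$ is the hidden value $\vartheta$ of that sample.
\end{itemize}
An unrevealed coordinate always has $|y(i)|\le M'$. So this procedure gives $(\theta,\xi_1,\ldots,\xi_{T+1})$ the law described above. Given these variables and $v$, the matrix $G$ has the law \eqref{eq-G}. W.h.p.\ at most $2n$ planted samples are used. The reduction knows $G$ and every $\mathcal F_{T+1}$-measurable quantity used below.

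\begin{lemma}\label{lem-events}
W.h.p.\ we have $\|m\|^2\le(q_*+\delta/2)n$, $\ \lambda_1^2\tr(D^4)\le(1-\kappa)n$, and
\begin{equation}\label{eq-increments}
\lambda_1^2\|m_{t-1}-m_{t-2}\|^2\le n\Delta_t\qquad\text{for all }1\le t\le T\,.
\end{equation}
Moreover, $\E\|m-m_{T-1}\|^2=O(1)$.
\end{lemma}
\begin{proof}
The first two bounds follow from the law of large numbers, using $\Psi(\gamma)<q_*+\delta/4$, \eqref{eq-M} and \eqref{eq-derivative}. For $t=1$, the bound \eqref{eq-increments} reads $\lambda_1^2\Psi(0)\le\Delta_1$, which is true.

For $t\ge2$, let $N_{t-1}$ count the indices $i$ with $|\xi_{t-1}(i)|>M(t-1)$. Then
\[
\|m_{t-1}-m_{t-2}\|^2\le\|m^0_{t-1}-m^0_{t-2}\|^2+4B^2N_{t-1}\,.
\]
Since $m_t^0$ is a martingale, the first term has mean $n(\Psi(\gamma_{t-1})-\Psi(\gamma_{t-2}))=n\Delta_t/\lambda_2^2$. Since $\mathfrak m$ is Lipschitz, its variance is $O(n\Delta_{t-1}^2)=O(n\Delta_t^2)$. By \eqref{eq-M}, the second term has mean at most $\omega n\Delta_t/2$ and variance $O(n\Delta_t^2)$. By Chebyshev's inequality, the sum exceeds $(\lambda_2^{-2}+2\omega)n\Delta_t=n\Delta_t/\lambda_1^2$ with probability $O(1/n)$. A union bound over $t$ proves \eqref{eq-increments}.

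In the same way,
\[
\E\|m-m_{T-1}\|^2\le n\big(\Psi(\gamma)-\Psi(\gamma_{T-1})\big)+4B^2n(p_T+p_{T+1})=O(1)\,.\qedhere
\]
\end{proof}

\subsection{Planting an AMP trajectory}

For $1\le t\le T$, let $b_t$ be the normalized component of $m_{t-1}$ orthogonal to $b_1,\ldots,b_{t-1}$. If this component vanishes, take any $\mathcal F_{t-1}$-measurable unit vector orthogonal to them. Let $P_t$ project onto the orthogonal complement of $b_1,\ldots,b_t$, with $P_0=I$. Note that $P_tm_{t-1}=0$. Define
\[
\mathcal A_t(x)=b_t(P_tx)^\top+(P_tx)b_t^\top+\langle b_t,x\rangle b_tb_t^\top\,.
\]
Every symmetric matrix $S$ satisfies $P_{t-1}SP_{t-1}=\mathcal A_t(Sb_t)+P_tSP_t$. In particular,
\begin{equation}\label{eq-decomp}
\frac{\lambda_1}{\sqrt n}\theta\theta^\top=\sum_{t=1}^T\mathcal A_t(a_t^*\theta)+\frac{\lambda_1}{\sqrt n}P_T\theta\theta^\top P_T\,,\qquad a_t^*=\frac{\lambda_1\langle\theta,b_t\rangle}{\sqrt n}\,.
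\end{equation}

The reduction does not know $a_t^*$. It uses instead
\[
\hat a_t=\frac{\lambda_1\langle m_{t-1},b_t\rangle}{\sqrt n}\ge0\,,\qquad a_t=\min\big(\hat a_t,\sqrt{\Delta_t}\big)\,.
\]
With fresh $g_t'\sim\mathcal N(0,I_n)$ and $\chi_t\sim\mathcal N(0,1)$, it forms
\[
\zeta_t=\frac{a_t}{\sqrt{\Delta_t}}\,\xi_t+\Big(1-\frac{a_t^2}{\Delta_t}\Big)^{1/2}g_t'\,,\qquad
\widetilde Y=\sum_{t=1}^T\big(\mathcal A_t(\zeta_t)+\chi_tb_tb_t^\top\big)+P_T\,\Sim(D,G)\,P_T\,.
\]
If $D$ violates \eqref{eq-subcritical} for the parameter $\lambda_1$, we replace $\Sim(D,G)$ by $0$.

\begin{lemma}\label{lem-full}
On an extended space there is a GOE matrix $W$ independent of $\theta$ such that
\[
\widetilde Y=\frac{\lambda_1}{\sqrt n}\theta\theta^\top+W+\OP\big(\sqrt{\log n}\big)\,.
\]
\end{lemma}
\begin{proof}
Apply Proposition~\ref{prop-sim} conditionally on $\mathcal F_{T+1}$. By Lemma~\ref{lem-events}, it gives
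\[
\Sim(D,G)=\frac{\lambda_1}{\sqrt n}rr^\top+W'+\OP(1)\,,
\]
where $W'$ is a GOE matrix independent of $(\mathcal F_{T+1},v)$. Note that $\theta$ is a function of $(\mathcal F_{T+1},v)$. We construct this coupling independently of the variables $g_t',\chi_t$.

\emph{The noise.} Let $\mathcal H_t$ be generated by $\theta$ and $(\xi_l,g_l',\chi_l)_{l\le t}$. Then $b_t$ and $a_t$ are $\mathcal H_{t-1}$-measurable. Hence $\zeta_t=a_t\theta+w_t$, where $(w_t,\chi_t)$ is standard Gaussian and independent of $\mathcal H_{t-1}$. Put
\[
W_t=\sum_{l=t+1}^T\big(\mathcal A_l(w_l)+\chi_lb_lb_l^\top\big)+P_TW'P_T\,.
\]
We claim that, given $\mathcal H_t$, the matrix $W_t$ is GOE on the range of $P_t$. For $t=T$ this holds because $W'$ is independent of $\mathcal H_T$.

Assume the claim for $t$. As $P_t$ is $\mathcal H_{t-1}$-measurable, $W_t$ is independent of $(w_t,\chi_t)$ given $\mathcal H_{t-1}$. The term $\mathcal A_t(w_t)+\chi_tb_tb_t^\top$ adds one row and column, in the direction $b_t$. Its off-diagonal entries are independent with variance $1$, and its diagonal entry has variance $2$. This proves the claim for $t-1$. Thus $W=W_0$ is a GOE matrix independent of $\theta$.

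\emph{The error.} By \eqref{eq-decomp},
\[
\widetilde Y-\frac{\lambda_1}{\sqrt n}\theta\theta^\top-W=\sum_{t=1}^T(a_t-a_t^*)\mathcal A_t(\theta)+\frac{\lambda_1}{\sqrt n}P_T(rr^\top-\theta\theta^\top)P_T+\OP(1)\,.
\]
Since $b_t\perp m_{t-2}$, the bound \eqref{eq-increments} shows that w.h.p.\ $a_t=\hat a_t$ for all $t$. The matrices $\mathcal A_t(\theta)$ are mutually orthogonal, with $\|\mathcal A_t(\theta)\|_\Fop^2\le2B^2n$. Given $\mathcal F_{t-1}$, the vector $b_t$ is fixed, and $\theta-m_{t-1}$ has independent centered entries. Therefore
\[
n\,\E(\hat a_t-a_t^*)^2=\lambda_1^2\,\E\langle\theta-m_{t-1},b_t\rangle^2\le\lambda_1^2B^2\,.
\]
So the sum is $\OP(\sqrt T)$.

Finally, $P_T\theta-P_Tr=P_T(m-m_{T-1})=\OP(1)$ by Lemma~\ref{lem-events}. As $\|\theta\|+\|r\|\le3B\sqrt n$, the second term is $\OP(1)$.
\end{proof}

\subsection{Putting it together}

\begin{proof}[Proof of Theorem~\ref{thm-amp}]
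Consider a large $n$ at which the algorithm succeeds. By Lemma~\ref{lem-full}, we can apply Lemma~\ref{lem-absorb} with $R^2=O(\log n)$. So there is a constant $C$ such that $p_\theta(\widetilde Y)\ge n^{-C}$ with probability at least $3\delta/8$.

Run the algorithm on $\lceil n^{C+1}\rceil$ independent copies of $\widetilde Y^\sharp$. With probability at least $3\delta/8-o(1)$, some output $X$, symmetric with $\|X\|_\Fop=1$, satisfies $|\theta^\top X\theta|\ge(q_*+\delta)n$. By Lemma~\ref{lem-events}, w.h.p.\ $|m^\top Xm|\le\|m\|^2\le(q_*+\delta/2)n$. Since $\theta=m+r$, this gives
\[
2|\langle Xm,r\rangle|+|r^\top Xr|\ge\delta n/2\,.
\]
We have $\|Xm\|\le B\sqrt n$ and $\|r\|\le2B\sqrt n$. By \eqref{eq-eig}, either $Xm/\|Xm\|$ or an eigenvector of $X$ is a unit vector $e$ with $|\langle e,r\rangle|\ge\delta\sqrt n/(8B)$. Since $r=Dv$, the vector $w=De/B$ satisfies
\[
\|w\|\le1\,,\qquad|\langle w,v\rangle|\ge c\sqrt n\,.
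\]

The reduction lists all such vectors $w$ over all outputs and applies Lemma~\ref{lem-list}. It obtains a constant correlation with $U$ with probability at least $\delta/4$. It uses $O(n)=O(d)$ samples and polynomially many calls to the algorithm. The choice of $n$ for a given $d$ is handled as in the proof of Theorem~\ref{thm-bbp}.
\end{proof}

\appendix
\section{Useful toolkit}\label{app-facts}

We record the standard facts used above. Lipschitz constants refer to the Frobenius norm.
\begin{enumerate}
\item[(F1)] \emph{Sudakov--Fernique inequality} \cite{Cha05}. Let $(X_w)$ and $(X_w')$ be continuous Gaussian processes on a compact set. Suppose $\E X_w=\E X_w'$ and $\E(X_w-X_{w'})^2\le\E(X_w'-X_{w'}')^2$ for all $w,w'$. Then $\E\max X_w\le\E\max X_w'$.

\item[(F2)] \emph{Gaussian concentration.} If $W$ is GOE and $f$ is $L$-Lipschitz, then $\E e^{t(f(W)-\E f(W))}\le e^{t^2L^2}$ for all real $t$.

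\item[(F3)] \emph{Talagrand's inequality} \cite{Tal96}. Let $\nu$ be a translate of the GOE law. For every law $\nu'$, there is a coupling of $Y'\sim\nu'$ and $Y\sim\nu$ with $\E\|Y-Y'\|_\Fop^2\le4\,\mathsf{KL}(\nu'\|\nu)$.

\item[(F4)] \emph{Gram matrices.} Let $\varepsilon\in(0,1]$. Let $H$ have at most $n$ rows and at most $\varepsilon n$ independent $\mathcal N(0,S)$ columns. Then w.h.p.\ $\|H^\top H-\tr(S)I\|_\op\le C\|S\|_\op\sqrt\varepsilon\,n$, for an absolute constant $C$. This follows from Bernstein's inequality for $\|Hu\|^2$ and a union bound over a $1/4$-net, as in \cite[Section~4.6]{Ver18}.

\item[(F5)] \emph{Aligning frames.} Let $A,A'\in\R^{N\times k}$ with $N>k$, and suppose $A^\top A=A'^\top A'\succeq s^2I$. Then some orthogonal $Q$ has $QA=A'$ and $\|Q-I\|_\Fop\le C_k\|A-A'\|_\Fop/s$. To see this, multiply both matrices by $(A^\top A)^{-1/2}$ and align the columns one at a time by plane rotations. The rotation taking a unit vector $a$ to $a'$ is at Frobenius distance $\sqrt2\|a-a'\|$ from $I$. It fixes the columns already aligned.
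\end{enumerate}

\small
\begin{thebibliography}{GWSV11}

\bibitem[BKW20]{BKW20} A. S. Bandeira, D. Kunisky, and A. S. Wein. Computational hardness of certifying bounds on constrained PCA problems. In \emph{ITCS}, 2020.

\bibitem[BMV+18]{BMV18} J. Banks, C. Moore, R. Vershynin, N. Verzelen, and J. Xu. Information-theoretic bounds and phase transitions in clustering, sparse PCA, and submatrix localization. \emph{IEEE Transactions on Information Theory}, 2018.

\bibitem[BM11]{BM11} M. Bayati and A. Montanari. The dynamics of message passing on dense graphs, with applications to compressed sensing. \emph{IEEE Transactions on Information Theory}, 2011.

\bibitem[Bol14]{Bol14} E. Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model. \emph{Communications in Mathematical Physics}, 2014.

\bibitem[BB20]{BB20} M. Brennan and G. Bresler. Reducibility and statistical-computational gaps from secret leakage. In \emph{COLT}, 2020.

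\bibitem[BBH18]{BBH18} M. Brennan, G. Bresler, and W. Huleihel. Reducibility and computational lower bounds for problems with planted sparse structure. In \emph{COLT}, 2018.

\bibitem[BJ23]{BJ23} G. Bresler and T. Jiang. Detection-recovery and detection-refutation gaps via reductions from planted clique. In \emph{COLT}, 2023.

\bibitem[BRST21]{BRST21} J. Bruna, O. Regev, M. J. Song, and Y. Tang. Continuous LWE. In \emph{STOC}, 2021.

\bibitem[BHJK25]{BHJK25} R.-D. Buhai, J.-T. Hsieh, A. Jain, and P. K. Kothari. The quasi-polynomial low-degree conjecture is false. In \emph{FOCS}, 2025.

\bibitem[CMW20]{CMW20} M. Celentano, A. Montanari, and Y. Wu. The estimation error of general first order methods. In \emph{COLT}, 2020.

\bibitem[Cha05]{Cha05} S. Chatterjee. An error bound in the Sudakov--Fernique inequality. arXiv:math/0510424.

\bibitem[DLB25]{DLB25} A. Damian, J. D. Lee, and J. Bruna. The generative leap: sharp sample complexity for efficiently learning Gaussian multi-index models. arXiv preprint, 2025.

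\bibitem[DPLB24]{DPLB24} A. Damian, L. Pillaud-Vivien, J. D. Lee, and J. Bruna. Computational-statistical gaps in Gaussian single-index models. In \emph{COLT}, 2024.

\bibitem[DKS17]{DKS17} I. Diakonikolas, D. M. Kane, and A. Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. In \emph{FOCS}, 2017.

\bibitem[FJSW26]{FJSW26} D. Fu, C. Jones, Y. Sohn, and A. S. Wein. Degree-$o(n)$ optimality of approximate message passing. arXiv:2611.35830.

\bibitem[GJJ+20]{GJJ20} M. Ghosh, F. G. Jeronimo, C. Jones, A. Potechin, and G. Rajendran. Sum-of-squares lower bounds for Sherrington--Kirkpatrick via planted affine planes. In \emph{FOCS}, 2020.

\bibitem[GWSV11]{GWSV11} D. Guo, Y. Wu, S. Shamai, and S. Verd\'u. Estimation in Gaussian noise: properties of the minimum mean-square error. \emph{IEEE Transactions on Information Theory}, 2011.

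\bibitem[HWX18]{HWX18} B. Hajek, Y. Wu, and J. Xu. Submatrix localization via message passing. \emph{Journal of Machine Learning Research}, 2018.

\bibitem[LM19]{LM19} M. Lelarge and L. Miolane. Fundamental limits of symmetric low-rank matrix estimation. \emph{Probability Theory and Related Fields}, 2019.

\bibitem[LKZ15]{LKZ15} T. Lesieur, F. Krzakala, and L. Zdeborov\'a. Phase transitions in sparse PCA. In \emph{ISIT}, 2015.

\bibitem[Li25]{Li25} Z. Li. Algorithmic contiguity from low-degree conjecture and applications in correlated random graphs. In \emph{APPROX/RANDOM}, 2025.

\bibitem[Li26a]{Li26a} Z. Li. Algorithmic contiguity from low-degree heuristic II: predicting detection-recovery gaps. arXiv:2604.17410.

\bibitem[Li26b]{Li26b} Z. Li. Almost sharp equivalence between approximate message passing and low-degree polynomials. arXiv:2609.06988.

\bibitem[MaW15]{MaWu15} Z. Ma and Y. Wu. Computational barriers in minimax submatrix detection. \emph{Annals of Statistics}, 2015.

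\bibitem[MaoW25]{MaoW25} C. Mao and A. S. Wein. Optimal spectral recovery of a planted vector in a subspace. \emph{Bernoulli}, 2025.

\bibitem[Mao26]{Mao26} S. Mao. The polynomial-time low-degree conjecture is false. arXiv:2607.20318.

\bibitem[MV21]{MV21} A. Montanari and R. Venkataramanan. Estimation of low-rank matrices via approximate message passing. \emph{Annals of Statistics}, 2021.

\bibitem[MW25]{MW25} A. Montanari and A. S. Wein. Equivalence of approximate message passing and low-degree polynomials in rank-one matrix estimation. \emph{Probability Theory and Related Fields}, 2025.

\bibitem[MWu24]{MWu24} A. Montanari and Y. Wu. Statistically optimal first-order algorithms: a proof via orthogonalization. \emph{Information and Inference}, 2024.

\bibitem[SW25]{SW25} Y. Sohn and A. S. Wein. Sharp phase transitions in estimation with low-degree polynomials. In \emph{STOC}, 2025.

\bibitem[Tal96]{Tal96} M. Talagrand. Transportation cost for Gaussian and other product measures. \emph{Geometric and Functional Analysis}, 1996.

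\bibitem[Ver18]{Ver18} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.

\bibitem[ZSWB22]{ZSWB22} I. Zadik, M. J. Song, A. S. Wein, and J. Bruna. Lattice-based methods surpass sum-of-squares in clustering. In \emph{COLT}, 2022.

\end{thebibliography}
\end{document}
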